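\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\PP}{\mathbb P}

\begin{document}

\begin{center}
{\Large\bf Green's functions and the modulus of continuity\\ of K\"ahler potentials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Green's function of a compact K\"ahler manifold is estimated in terms of how well the metric can be approximated, in the sup norm of potentials, by metrics of bounded volume density. The estimate contains the known entropy and Orlicz criteria. It also gives a lower bound with no hypothesis on the volume density: it suffices that the potential have modulus of continuity $(\log\log\frac1r)^{-\gamma}$ with $\gamma>1$. In every dimension $n\ge2$ this fails for all $\gamma<1$. In particular, a bound on the potential does not control the Green's function, although we show that it controls the spectral gap. The same examples answer Ko\l odziej's continuous subsolution problem in the negative.
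\end{abstract}

\section{Introduction}

On a compact Riemannian manifold, the theorem of Cheng and Li \cite{CL} bounds the Green's function from below in terms of the diameter, the volume and a lower bound for the Ricci curvature. Guo, Phong and Sturm \cite{GPS} discovered that for K\"ahler metrics the curvature assumption can be traded for integral bounds on the volume density $e^F$. Their main theorem assumes an $L^{1+\epsilon}$ bound on $e^F$, together with a condition on $e^{-F}$.

Both hypotheses have since been weakened. Guo, Phong, Song and Sturm \cite{GPSS1} replaced the first by a bound on the $p$-th entropy, $p>n$, and allowed the volume to collapse. The condition on $e^{-F}$ was removed in \cite{GT,GPSS2}; see also \cite{V1,NV}. L.~Zhang and Z.~Zhang \cite{LZ} treated Orlicz conditions of Ko\l odziej's type, and W.~Zhang and Y.~Zhang \cite{ZZ1,ZZ2} sharpened the integrability exponents. In this line of work the density is assumed to be integrable enough to force an $L^\infty$ estimate for the Monge--Amp\`ere equation.

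Our first goal is to find out whether the density is needed at all, or whether the potential of the metric already controls the Green's function. On a Riemann surface it does: adding $dd^c\varphi$ to the metric changes the normalized Green's function by $\varphi(x)+\varphi(y)$ and a constant. We shall see that in higher dimensions a bound on the potential is not enough, but a very weak modulus of continuity is, and we locate the critical exponent. Our second goal is to draw a consequence for the complex Monge--Amp\`ere equation.

\medskip
Here is the setting. Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n$, let $\mu_X$ be its volume form normalized to have mass one, and write $dd^c=i\partial\bar\partial$. Fix $A>0$. We consider K\"ahler metrics
\[
\omega=\theta+dd^c\varphi,\qquad \theta\le A\omega_X,
\]
where $\theta$ is a smooth closed real $(1,1)$-form. This covers any bounded set of K\"ahler classes, in particular the classes $[\chi+t\omega_X]$ of \cite{GPS}. Put
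\[
V=\int_X\omega^n,\qquad \mu=\omega^n/V=e^F\mu_X,\qquad \Delta=\operatorname{tr}_\omega dd^c .
\]
We work with $g=VG$, where $G$ is the Green's function of $\omega$. Thus $\int g(x,\cdot)\,d\mu=0$ and
\begin{equation}\label{green}
f(x)-\int_X f\,d\mu=-\int_X g(x,\cdot)\,\Delta f\,d\mu\qquad (f\in C^2(X)).
\end{equation}

Let $\cP$ be the set of continuous $\omega$-plurisubharmonic ($\omega$-psh) functions. For $u\in\cP$ put $\omega_u=\omega+dd^cu$ and $\mu_u=\omega_u^n/V$. Given $0<m\le1$, call a pair $(u,s)\in\cP\times\mathbb R$ \emph{$m$-admissible} if $s\ge\log(e/m)$ and
\[
\mu_u(E)\le e^s\mu_X(E)+m\qquad\text{for all Borel sets }E .
\]
Define
\[
K(m)=\inf\big\{\osc u+m^{1/n}s:\ (u,s)\text{ is $m$-admissible}\big\},\qquad
\cD=\int_0^1K(m)\,\frac{dm}m .
\]

\begin{theorem}\label{t1}
There is a constant $C$, depending only on $(X,\omega_X)$ and $A$, such that the following hold for all $x\in X$.

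{\rm(i)} $\ -\inf_X g(x,\cdot)+\|g(x,\cdot)\|_{L^1(\mu)}\le C\,\cD$.

{\rm(ii)} If $n\ge2$, $0<m\le\frac1{24}$ and $b=C(\cD+K(m)/m)$, then
\[
\mu\big(|g(x,\cdot)|>b\big)\le12m,\qquad \mu\big(|\nabla g(x,\cdot)|_\omega^2>b/m\big)\le14m .
\]

{\rm(iii)} The first positive eigenvalue of $-\Delta$ satisfies $\lambda_1^{-1}\le C\sup_mK(m)$.
\end{theorem}

The choice $u=0$ leads back to conditions on the density. The new cases come from choosing $u$ so as to regularize $\varphi$. Let $\varpi_\varphi(r)=\sup\{|\varphi(x)-\varphi(y)|:d_{\omega_X}(x,y)\le r\}$.

\begin{theorem}\label{t2}
With $C$ depending only on $(X,\omega_X)$ and $A$, each of the following holds:
\begin{align*}
&{\rm(a)}\quad -\inf g\le C\cD\le C^2\Big(1+\int_0^\infty\mu(F>s)^{1/n}\,ds\Big),\\
&{\rm(b)}\quad -\inf g\le C\cD\le C^2\Big(1+\log^+\frac1V+\int_0^{1/e}\frac{\varpi_\varphi(r)}{r\log(1/r)}\,dr\Big),\\
&{\rm(c)}\quad \lambda_1^{-1}\le C\Big(1+\log^+\frac1V+\osc\varphi\Big).
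\end{align*}
\end{theorem}

By Chebyshev's inequality, (a) applies as soon as $\int\Psi(F^+)\,d\mu$ is bounded for an increasing $\Psi$ with $\int^\infty\Psi^{-1/n}<\infty$. This is Ko\l odziej's condition \cite{K}, so (a) contains the lower bounds quoted above. Under a bound on the $p$-th entropy one has $K(m)\le Cm^{1/n-1/p}$, and Theorem \ref{t1}(ii) is then the optimal weak-type estimate of \cite{ZZ2}.

Parts (b) and (c) assume nothing about $F$. They apply, for instance, to the metrics $\frac12\sum_i dd^c[\log(1+|z_i|^2)+\frac1k\log(1+|z_i|^{2k})]$ on $(\PP^1)^n$, whose densities are not even uniformly integrable. Moduli of $\log\log$ type were used to bound diameters in \cite{GGZ,V2}. The integral in (b), with $\varpi^{1/n}$ in place of $\varpi$, appears in the work of Ko\l odziej and Nguyen \cite{KN} on the Dirichlet problem. We avoid the exponent $1/n$ by means of Lemma \ref{l1} below.

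\begin{corollary}\label{c1}
Let $n\ge2$. Assume that $\|e^F\|_{L^{1+\epsilon}(\mu_X)}\le N$, or else that $V\ge1/N$ and $\|\varphi\|_{C^\epsilon}\le N$. Then, with $C$ depending also on $\epsilon$ and $N$, for all $t\ge2$
\[
\mu\big(|g(x,\cdot)|>t\big)\le C\Big(\frac{\log t}{t}\Big)^{\frac n{n-1}},\qquad
\mu\big(|\nabla g(x,\cdot)|_\omega>t\big)\le C\Big(\frac{\log t}{t^2}\Big)^{\frac n{2n-1}} .
\]
\end{corollary}

This implies all the $L^q$ bounds in \cite[Theorem 2]{GPS}. Under the first assumption, the integral estimate of \cite{ZZ1} gives the first inequality with $(\log t)^{1+\delta}$ in place of $\log t$.

By Theorem \ref{t2}(b), the modulus $(\log\log\frac1r)^{-\gamma}$ gives a uniform lower bound for $g$ when $\gamma>1$. In view of (c), one might expect $\gamma=0$ to suffice. It does not.

\begin{theorem}\label{t3}
Let $X=\PP^1\times\PP^1\times Z$, where $Z$ is a point or any compact K\"ahler manifold. Let $\omega_X$ be the product of the Fubini--Study metrics and a metric on $Z$. There are K\"ahler metrics $\omega_j=\omega_X+dd^c\varphi_j$ such that, for every $\gamma\in[0,1)$,
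\[
\varpi_{\varphi_j}(r)\le C_\gamma\Big(\log\log\frac1r\Big)^{-\gamma}\qquad\text{for all $j$ and all }r\le e^{-e},
\]
and whose Green's functions satisfy $\inf g_j\to-\infty$.
\end{theorem}

Thus $\gamma=1$ is the critical exponent in every dimension $n\ge2$. We do not decide what happens at $\gamma=1$ itself.

\medskip
We turn to the application. Ko\l odziej \cite{K0} proved that the Dirichlet problem for the complex Monge--Amp\`ere equation has a bounded solution whenever it has a bounded subsolution. The continuous subsolution problem asks whether ``bounded'' can be replaced by ``continuous''. The answer is yes under the Dini condition of \cite{KN}, and the general case is described as open in \cite{HDLH}.

\begin{theorem}\label{t4}
There are a ball $B\subset\mathbb C^2$, a psh function $\phi\in C(\overline B)$ vanishing on $\partial B$, and a compactly supported, absolutely continuous measure $0\le\nu\le(dd^c\phi)^2$ on $B$, such that
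\[
(dd^c\psi)^2=\nu\ \text{ in }B,\qquad \psi=0\ \text{ on }\partial B
\]
has no psh solution $\psi\in C(\overline B)$.
\end{theorem}

\section{Proof of Theorem \ref{t1}}

The idea of comparing a linear equation with a Monge--Amp\`ere equation is taken from \cite{GPS}, and the iteration is of the type used in \cite{K,GPT}. Following Guedj and Lu \cite{GL}, we use envelopes in place of auxiliary equations. We need four standard facts; see \cite{GZ} for all but the last assertion in (F4), for which see \cite{Be,To}.

\begin{itemize}
\item[(F1)] There are $\alpha_0,C_0>0$, depending only on $(X,\omega_X)$ and $A$, such that $\int e^{-\alpha_0(v-\sup v)}d\mu_X\le C_0$ for all $A\omega_X$-psh functions $v$ \cite{Ti}.
\item[(F2)] If $u,v\in\cP$ and $0\le j\le n$, then $\int_{\{v<u\}}\omega_v^j\wedge\omega_u^{n-j}\le\int_{\{v<u\}}\omega_v^n$.
\item[(F3)] If $u,v\in\cP$ and $v\le u$, then $\mu_v\le\mu_u$ on $\{v=u\}$.
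\item[(F4)] For continuous $f$, the largest $\omega$-psh function $P(f)\le f$ belongs to $\cP$, and $\mu_{P(f)}$ is carried by $\{P(f)=f\}$. If $f$ is smooth, then on this set $\omega+dd^cf\ge0$ and $\mu_{P(f)}=(\omega+dd^cf)^n/V$.
\end{itemize}

An $m$-admissible pair is $m'$-admissible for all $m'>m$. Hence
\begin{equation}\label{mono}
m\mapsto m^{-1/n}K(m)\quad\text{is nonincreasing.}
\end{equation}

The first lemma transfers a sublevel set estimate from $\mu_u$ to $\mu$, at a cost which is linear in $\osc u$.

\begin{lemma}\label{l1}
Let $u,\psi\in\cP$ with $-\varepsilon\le u\le0$, and let $0<\lambda<1$. Then
\[
\mu(\psi<-\varepsilon/\lambda)\le\mu_u(\psi<u)+n\lambda\,\mu_\psi(\psi<u).
\]
\end{lemma}

\begin{proof}
The function $v=\lambda\psi+(1-\lambda)u+\varepsilon$ lies in $\cP$, and
\[
\{\psi<-\varepsilon/\lambda\}\subset\{v<0\}\subset\{\psi<u\}.
\]
By (F2) with $j=0$, we have $\mu(v<0)\le\mu_v(v<0)\le\mu_v(\psi<u)$. Expand $\omega_v^n=(\lambda\omega_\psi+(1-\lambda)\omega_u)^n$ and apply (F2) to each term containing $\omega_\psi$. The coefficients of these terms add up to $1-(1-\lambda)^n\le n\lambda$.
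\end{proof}

\begin{lemma}\label{l2}
Let $m\le\frac1{24}$ and let $(u,s)$ be $m$-admissible. If $\psi\in\cP$ and $\mu_\psi(\psi<u)\le16m$, then $\mu_u(\psi<u-t)\le2m$ for some $0<t\le Cm^{1/n}s$.
\end{lemma}

\begin{proof}
Put $\rho=(64m/3)^{1/n}<1$ and
\[
v=P\Big(\min\Big\{u,\ u+\frac{\psi-u}\rho\Big\}\Big).
\]
Then $v\le u$ and $\rho v+(1-\rho)u\le\psi$. By (F4), $\mu_v$ is carried by the union of the sets $\{v=u\}$ and $\{\psi<u,\ \rho v+(1-\rho)u=\psi\}$. By (F3), $\mu_v\le\mu_u$ on the first set, and $\rho^n\mu_v\le\mu_{\rho v+(1-\rho)u}\le\mu_\psi$ on the second. Hence
\[
1\le\mu_u(v=u)+16m\rho^{-n}=\mu_u(v=u)+\tfrac34 .
\]
Admissibility now gives $\mu_X(v=u)\ge e^{-s}/5$.

Normalize $\varphi$ by $\sup(\varphi+u)=0$, and let $c=\sup(\varphi+v)$. Both $\varphi+u$ and $\varphi+v$ are $A\omega_X$-psh. Since $\varphi+u\le c$ on $\{v=u\}$, (F1) applied to $\varphi+u$ gives $e^{-\alpha_0c}\le5C_0e^s$. Applying (F1) to $\varphi+v$, we get
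\[
\int_Xe^{-\alpha_0(\varphi+v)}d\mu_X\le5C_0^2e^s .
\]
Moreover $\varphi+v\le v-u\le(\psi-u)/\rho$. By Chebyshev's inequality and admissibility,
\[
\mu_u(\psi<u-t)\le m+5C_0^2e^{2s-\alpha_0t/\rho}.
\]
For $t=\rho\,\alpha_0^{-1}(3s+\log(5C_0^2))$ the last term is $e^{-s}\le m$.
\end{proof}

\begin{lemma}\label{l3}
Let $m\le\frac1{24}$. Suppose that $f\in C^\infty(X)$ satisfies $\mu(f<0)\le12m$ and $\Delta f\le1$ on $\{f<0\}$. Then
\[
\mu\big(f<-C_1K(m)\big)\le4m,
\]
where $C_1$ depends only on $(X,\omega_X)$ and $A$.
\end{lemma}

\begin{proof}
Let $\psi=P(f/4)$. By (F4) and the arithmetic-geometric inequality,
\[
\mu_\psi(\psi<0)\le\Big(1+\frac1{4n}\Big)^n\mu(f<0)\le16m .
\]
Choose an $m$-admissible pair $(u,s)$ with $\sup u=0$ and $\osc u+m^{1/n}s\le2K(m)$. Let $t$ be given by Lemma \ref{l2}. Lemma \ref{l1}, applied to $\psi+t$ with $\lambda=1/(8n)$, yields
\[
\mu(\psi<-t-8n\osc u)\le2m+2m .
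\]
Since $\psi\le f/4$ and $t+8n\osc u\le CK(m)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(i)]
Let $f$ be smooth with $\Delta f\le1$ on $X$, and suppose that $\mu(f<c)\le\frac12$. Put $m_j=3^{-j}/24$. By Lemma \ref{l3} and induction,
\[
\mu\Big(f<c-C_1\sum_{i<j}K(m_i)\Big)\le12m_j\qquad\text{for all }j .
\]
By \eqref{mono}, $K(m_j)\le3K(m)$ for $m\in[m_{j+1},m_j]$, so $\sum_jK(m_j)\le3\cD$. Therefore
\begin{equation}\label{median}
f\ge c-3C_1\cD\quad\text{on }X .
\end{equation}

For smooth $\eta$, put $f_\eta(x)=\int g(x,\cdot)\eta\,d\mu$. Then $f_\eta$ has mean zero and $\Delta f_\eta=\int\eta\,d\mu-\eta$. If $|\eta|\le1$, we apply \eqref{median} to $\pm f_\eta/2$ with $c$ a median, and find $|f_\eta|\le\osc f_\eta\le12C_1\cD$. By duality,
\[
\|g(x,\cdot)\|_{L^1(\mu)}\le12C_1\cD\qquad\text{for all }x.
\]
Next let $\eta\ge0$ and $\int\eta\,d\mu=1$. Then $\Delta f_\eta\le1$, and $\|f_\eta\|_{L^1(\mu)}\le12C_1\cD$ by the symmetry of $g$. So \eqref{median} applies with $c=-24C_1\cD$ and gives $f_\eta\ge-27C_1\cD$. Letting $\eta\mu$ tend to a Dirac mass, we obtain $g\ge-27C_1\cD$.
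\end{proof}

For the remaining parts we turn Lemma \ref{l3} into a capacity inequality, and then use Maz'ya's truncation method \cite{M}. Gradients are taken with respect to $\omega$, and normalized so that $\int|\nabla f|^2d\mu=-\int f\Delta f\,d\mu$.

\begin{lemma}\label{l4}
Let $m\le\frac1{24}$, and let $0\le f\le1$ be a Lipschitz function with $\mu(f>0)\le12m$ and $\mu(f=1)\ge6m$. Then $\int|\nabla f|^2d\mu\ge m/(CK(m))$.
\end{lemma}

\begin{proof}
Replace $f$ by $(f-\delta)^+/(1-\delta)$, where eventually $\delta\to0$. We may then assume that $f$ is supported in a smoothly bounded open set $U$ with $\mu(U)\le12m$. Solve $\Delta v=1$ in $U$ with $v=0$ on $\partial U$. Then $v<0$ in $U$, and by Hopf's lemma $v$ extends to a smooth function on $X$ which is positive off $\overline U$. By Lemma \ref{l3}, $\mu(v<-t)\le4m$ for $t=C_1K(m)$.

On $U$, the function $W=t(e^{v/t}-1)$ satisfies $-t\le W\le0$ and $\Delta W\ge e^{v/t}$, and
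\[
\int_U|\nabla W|^2d\mu\le\int_U\langle\nabla W,\nabla v\rangle\,d\mu=-\int_UW\,d\mu\le12mt .
\]
The set $\{f=1,\ v\ge-t\}$ has measure at least $2m$. Hence
\[
\frac{2m}e\le\int_Uf\Delta W\,d\mu\le\|\nabla f\|_{L^2(\mu)}\sqrt{12mt}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(ii) and (iii)]
Let $f$ be either a smooth function or $g(x,\cdot)$. Now put $m_j=2^{-j}/24$ and $t_j=\inf\{t:\mu(f>t)\le12m_j\}$. Then $\mu(f>t_j)\le12m_j$ and $\mu(f\ge t_{j+1})\ge6m_j$. Lemma \ref{l4}, applied to the truncation of $f$ between $t_j$ and $t_{j+1}$, gives
\begin{equation}\label{shell}
(t_{j+1}-t_j)^2\le C\,\frac{K(m_j)}{m_j}\int_{\{t_j<f<t_{j+1}\}}|\nabla f|^2d\mu .
\end{equation}

Take $f=g(x,\cdot)$. Green's formula, applied to the truncation of $f$ between two levels $t<t'$, shows that
\begin{equation}\label{energy}
\int_{\{t<f<t'\}}|\nabla f|^2d\mu\le t'-t .
\end{equation}
Thus $t_{j+1}-t_j\le CK(m_j)/m_j$, and $t_0\le C\cD$ by (i). If $n\ge2$, then \eqref{mono} gives $\sum_{i\le j}K(m_i)/m_i\le CK(m_j)/m_j$. For $m_{j+1}<m\le m_j$ it follows that $t_{j+1}\le b$, and so $\mu(f>b)\le12m$. Also $f\ge-b$ by (i). This proves the first inequality of (ii). By \eqref{energy}, $\int_{\{f\le b\}}|\nabla f|^2d\mu\le2b$, and the second inequality follows from Chebyshev's inequality.

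Now let $f$ be smooth, so that $t_0$ is its unique median. By the Cauchy--Schwarz inequality,
\[
(t_{j+1}-t_0)^2\le C\sum_{i\le j}2^{(j-i)/2}(t_{i+1}-t_i)^2 .
\]
Together with \eqref{shell}, this gives
\begin{align*}
\int\big((f-t_0)^+\big)^2d\mu&\le12\sum_jm_j(t_{j+1}-t_0)^2\\
&\le C\sum_im_i(t_{i+1}-t_i)^2\le C\sup K\int|\nabla f|^2d\mu .
\end{align*}
Adding the same inequality for $-f$ proves (iii).
\end{proof}

\section{Proof of Theorem \ref{t2}}

By Theorem \ref{t1}, we only have to estimate $K$.

\medskip\noindent(a) Let $s(m)=\inf\{s\ge0:\mu(F>s)\le m\}$. The pair $(0,\,s(m)+\log(e/m))$ is $m$-admissible, so
\begin{equation}\label{Kdens}
K(m)\le m^{1/n}\big(s(m)+\log(e/m)\big).
\end{equation}
By Fubini's theorem, $\int_0^1m^{1/n-1}s(m)\,dm=n\int_0^\infty\mu(F>s)^{1/n}ds$. This proves (a).

\medskip\noindent(b) For $0<r\le1/e$, average $\varphi$ against a smooth kernel supported within distance $r$ of the diagonal. We obtain a smooth function $\varphi_r$ with
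\[
|\varphi_r-\varphi|\le\varpi_\varphi(r),\qquad |dd^c\varphi_r|_{\omega_X}\le Cr^{-2}\osc\varphi .
\]
Let $u=P(\varphi_r-\varphi)$. Constants are $\omega$-psh, so $|u|\le\varpi_\varphi(r)$. On the contact set,
\[
0\le\omega+dd^c(\varphi_r-\varphi)=\theta+dd^c\varphi_r\le C(1+\osc\varphi)r^{-2}\omega_X .
\]
By (F4), $\mu_u\le CV^{-1}(1+\osc\varphi)^nr^{-2n}\mu_X$. Hence
\begin{equation}\label{Kmod}
K(m)\le2\varpi_\varphi(r)+Cm^{1/n}\Big(\log\frac e{rm}+\log^+\frac1V+\osc\varphi\Big).
\end{equation}
Let $I$ be the integral in (b), and take $r=r(m)=\exp(-m^{-1/2n})$. Then $\int_0^1\varpi_\varphi(r(m))\,dm/m=2nI$. Also $\osc\varphi\le C\varpi_\varphi(e^{-e})\le CI$. Integrating \eqref{Kmod} against $dm/m$ proves (b).

\medskip\noindent(c) Take $u=P(-\varphi)$. Then $\osc u\le\osc\varphi$, and $0\le\theta\le A\omega_X$ on the contact set. So $\mu_u\le CV^{-1}\mu_X$, and $K(m)\le\osc\varphi+C(1+\log^+\frac1V)$ for all $m$. \qed

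\begin{proof}[Proof of Corollary \ref{c1}]
In both cases $K(m)\le Cm^{1/n}\log(e/m)$. In the first case this follows from \eqref{Kdens}, since $\mu(F>s)\le Ce^{-\epsilon s}$. In the second it follows from \eqref{Kmod} with $r=m^{1/(n\epsilon)}/e$. For large $t$, apply Theorem \ref{t1}(ii) with $m$ a large multiple of $(t^{-1}\log t)^{n/(n-1)}$, respectively of $(t^{-2}\log t)^{n/(2n-1)}$. For bounded $t$ there is nothing to prove.
\end{proof}

\section{Proof of Theorem \ref{t3}}

Let $Y=\PP^1\times\PP^1$, with affine coordinates $(z,w)$ and
\[
\omega_Y=dd^c\log(1+|z|^2)+dd^c\log(1+|w|^2).
\]
In this section $N$ is a large integer and $L=N\log N$. The constants in $C$ and $O(\cdot)$ are absolute.

\begin{proposition}\label{p1}
There are a function $\varphi\in C^\infty(Y)$ with $\omega:=\omega_Y+dd^c\varphi\ge0$, an open set $\Omega\subset Y$ with $\overline\Omega\subset\{|z|<1\}$, and a smooth function $h\ge0$ on $\overline\Omega$, such that:

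{\rm(i)} $|\varphi|\le C\log L$ and $|d\varphi|_{\omega_Y}\le\exp(e^{6L})$;

{\rm(ii)} $\omega>0$ and $dd^ch\wedge\omega\le\frac34\omega^2$ on $\Omega$, and $\int_\Omega\omega^2\le e^{-L}$;

{\rm(iii)} $h=L/2$ on $\partial\Omega$, and $h<5$ at some point of $\Omega$.
\end{proposition}

In probabilistic terms, the Brownian motion of $\omega$ needs a time of order $L$ to leave $\Omega$, although the potential has size only $\log L$. The set $\Omega$ will lie in a very thin tube around a curve of high degree, along which $\omega_Y$ resembles a hyperbolic metric.

\begin{proof}
\textbf{Step 1: a model on the quadrant.} For $\alpha,\beta>0$ put
\[
\Phi=\log\Big(\frac1\alpha+\frac1\beta\Big),\qquad h=\Phi+\sqrt{1+\frac\alpha\beta}+\alpha+\beta .
\]
The function $\Phi$ is decreasing in each variable. With $p=\alpha/(\alpha+\beta)$ and $q=1-p$,
\[
\begin{pmatrix}\alpha^2\Phi_{\alpha\alpha}&\alpha\beta\Phi_{\alpha\beta}\\ \alpha\beta\Phi_{\alpha\beta}&\beta^2\Phi_{\beta\beta}\end{pmatrix}
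=\begin{pmatrix}1-p^2&-pq\\-pq&1-q^2\end{pmatrix}.
\]
This matrix has determinant $2pq$. So $\Phi$ is strictly convex, and the operator $\mathcal L=\operatorname{tr}\big((D^2\Phi)^{-1}D^2\big)$ is
\[
\mathcal L=\frac{1+q}{2q}\,\alpha^2\partial_\alpha^2+\alpha\beta\,\partial_\alpha\partial_\beta+\frac{1+p}{2p}\,\beta^2\partial_\beta^2 .
\]
On functions of $x=\alpha/\beta$ it acts by $\mathcal Lf=\frac12x(1+x)^2f''+(1+x)f'$. Hence $\mathcal L\sqrt{1+x}=\frac18(4-x)\sqrt{1+x}\le1$. Since $\mathcal L\Phi=2$, we obtain
\begin{equation}\label{Lh}
\mathcal Lh\le3 .
\end{equation}
Also $\Phi\ge\log\frac4{\alpha+\beta}\ge-\frac{\alpha+\beta}2$. Therefore $h>0$, and
\begin{equation}\label{sub}
h\le\frac L2\quad\Longrightarrow\quad\alpha+\beta\le L,\qquad\frac\alpha\beta\le\frac{L^2}4,\qquad\alpha,\beta\ge e^{-L/2}.
\end{equation}
Finally, $h(1,1)<5$.

\medskip\noindent\textbf{Step 2: the curve.} We use a multiplicative variant of the lacunary construction of Ramey and Ullrich \cite{RU}. Let
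\[
q_j(z)=Nz^{N^j},\qquad S_j=\begin{pmatrix}q_j&1\\1&0\end{pmatrix},\qquad S(z)=S_N\cdots S_1 .
\]
We have $\det S=\pm1$ and $\|S_j^{\pm1}\|\le1+|q_j|$. Thus the entries of $S^{\pm1}$ are polynomials of degree at most $D=2N^N=2e^L$, and
\[
\|S^{\pm1}\|\le H\max(1,|z|)^D,\qquad H:=(1+N)^N\le e^{2L}.
\]
Put $a=-\log|z|^2$ and $e_0=(1,0)^T$. We claim that
\begin{equation}\label{curve}
\log|S(z)e_0|=\log^+(1/a)+O(\log N)\qquad\text{for }a\ge e^{-L}.
\end{equation}

Let $l\in[1,N]$ be the largest integer with $N^la\le1$, or $l=0$ if there is none. Then $l\log N=\log^+(1/a)+O(\log N)$. Write $S_j\cdots S_1e_0=(Q_j,Q_{j-1})^T$, so that $Q_j=q_jQ_{j-1}+Q_{j-2}$, with $Q_0=1$ and $Q_{-1}=0$. For $j\le l$ we have $|q_j|=Ne^{-N^ja/2}\ge N/2$. By induction, $|Q_{j-1}|\le|Q_j|$ and $Q_j/Q_{j-1}=q_j(1+O(1/N))$. Since $\sum_{j\le l}N^ja\le2$, it follows that
\[
\log|S_l\cdots S_1e_0|=l\log N+O(1).
\]
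The factor $S_{l+1}$ changes this logarithm by at most $\log(1+N)$. For $j\ge l+2$ we have $|q_j|\le Ne^{-N/2}\le1/N$, so the remaining factors change it by at most $1$ in total. This proves \eqref{curve}.

\medskip\noindent\textbf{Step 3: the tube.} Let $v=(v_0,v_1)^T$ be homogeneous coordinates, $w=v_1/v_0$, and put
\[
(y_0,y_1)^T=S(z)^{-1}v,\qquad t=y_1/y_0,\qquad\xi=-\log|t|^2 .
\]
The functions $(z,t)$ identify
\[
U=\{a>e^{-L},\ |t|<\tfrac12H^{-2}\}\subset Y
\]
with a bidisc. On $\overline U$ we have $v/y_0=S(z)(1,t)^T$ and $|S(z)(0,t)^T|\le\frac12H^{-1}\le\frac12|S(z)e_0|$. So by \eqref{curve},
\begin{equation}\label{tube}
\log|v/y_0|^2=2\log^+(1/a)+O(\log N)\qquad\text{on }\overline U .
\end{equation}

Regard $y_1$ as a section of $\mathcal O(D,1)$, with norm $\|y_1\|=|y_1|\,|v|^{-1}(1+|z|^2)^{-D/2}\le H$. Define
\[
\varphi_{\rm out}=e^{-2L}\log\big(\|y_1\|^2/H^2\big)\le0 .
\]
This function is $\omega_Y$-psh on $Y$, because $e^{-2L}D\le1$. By \eqref{tube},
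\begin{equation}\label{out}
\varphi_{\rm out}=-e^{-2L}\xi+O(e^{-L})\qquad\text{on }\overline U .
\end{equation}

\medskip\noindent\textbf{Step 4: gluing in the model.} Fix a smooth concave nondecreasing function $\kappa$ with $\kappa(x)=x$ for $x\le1$ and $\kappa$ constant on $[2,\infty]$. Put $\sigma=e^{-4L}$ and $a_0=\frac12L^{-2}e^{-L/2}>e^{-L}$. On $\overline U$ define
\[
\hat a=\kappa(a)+a_0,\qquad\alpha=L^2\hat a,\qquad\beta=\hat a+2L\,\kappa\Big(\frac{\sigma\xi}{2L}\Big).
\]
The functions $\alpha,\beta$ are smooth, positive and plurisuperharmonic. Hence $\Phi=\Phi(\alpha,\beta)$ is smooth and psh. Since $\beta\ge\hat a$, we have $L^{-2}\le\hat ae^\Phi\le2$, and therefore
\begin{equation}\label{Phi}
\Phi=\log^+(1/a)-\log^+(a_0/a)+O(\log N).
\end{equation}
On $\overline U$ set
\[
\varphi_{\rm in}=2\Phi-\log|v/y_0|^2-\log(1+|z|^2)-2M ,
\]
so that $\omega_Y+dd^c\varphi_{\rm in}=2dd^c\Phi\ge0$. By \eqref{tube} and \eqref{Phi}, we can take for $M$ a large fixed multiple of $\log N$ such that
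\begin{equation}\label{in}
\big|\varphi_{\rm in}+2M+2\log^+(a_0/a)\big|\le M .
\end{equation}

Let $\widetilde\max$ be the regularized maximum of \cite[Lemma I.5.18]{De}. It is smooth, preserves $\omega_Y$-psh functions, and lies between $\max$ and $\max+1$. An argument which is smaller than another one by at least $2$ can be omitted from it. Define
\[
\varphi=\begin{cases}\widetilde\max(\varphi_{\rm in},\varphi_{\rm out},-4M)&\text{on }U,\\ \widetilde\max(\varphi_{\rm out},-4M)&\text{on }Y\setminus U.\end{cases}
\]
The boundary of $U$ has two parts.
\begin{itemize}
\item Where $a=e^{-L}$, \eqref{in} gives $\varphi_{\rm in}\le-L/2<-4M-2$.
\item Where $|t|=\frac12H^{-2}$, we have $\xi=O(L)$, so $\varphi_{\rm out}\ge-1$, while $\varphi_{\rm in}\le-M<-3$.
\end{itemize}
Thus the two definitions agree near $\partial U$. Near $\{y_1=0\}$ the argument $\varphi_{\rm out}$ can be omitted. So $\varphi$ is smooth and $\omega_Y$-psh, and $-4M\le\varphi\le1$.

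The differential $d\varphi$ is a convex combination of the differentials of the arguments which cannot be omitted. Where $\varphi_{\rm out}\ge-4M-2$, we have $\|y_1\|\ge\exp(-e^{3L})$, and $|d\varphi_{\rm out}|\le e^{CL}/\|y_1\|$ by the bounds on $S^{-1}$ and its degree. On $U$, the differentials of $t$, $\alpha$ and $\log|v/y_0|^2$ are bounded by $e^{CL}$, and so is the gradient of $\Phi$ in the variables $(\alpha,\beta)$. The last term of $\beta$ has differential at most $e^{CL}/|t|$, and it is constant for $\xi\ge4Le^{4L}$. These bounds prove (i).

\medskip\noindent\textbf{Step 5: the set $\Omega$.} Consider $h=h(\alpha,\beta)$ on $\overline U$, and let $\Omega=\{h<L/2\}$. At a point where $h\le L/2$, \eqref{sub} gives
\[
2a_0\le\hat a\le1/L,\qquad4\hat a\le\beta\le L .
\]
So neither cut-off is active there:
\begin{equation}\label{lin}
\alpha=L^2(a+a_0),\qquad\beta=a+a_0+\sigma\xi .
\end{equation}
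Moreover $a\ge a_0$ and $\xi\ge a_0/\sigma\ge e^{3L}$. Hence $\overline\Omega\subset U$. On $\overline\Omega$ we have $\varphi_{\rm in}\ge-3M$ by \eqref{in}, and $\varphi_{\rm out}\le1-e^L$ by \eqref{out}. Thus $\varphi=\varphi_{\rm in}$ and $\omega=2dd^c\Phi$ on $\Omega$.

By \eqref{lin}, $\alpha$ and $\beta$ are pluriharmonic on $\Omega$ and $\partial\alpha\wedge\partial\beta\ne0$. In the coframe $\partial\alpha,\partial\beta$, the matrix of $dd^cf(\alpha,\beta)$ is therefore the real Hessian $D^2f$. It follows that $\omega>0$ and $\operatorname{tr}_\omega dd^ch=\frac12\mathcal Lh\le\frac32$, by \eqref{Lh}. Equivalently, $dd^ch\wedge\omega\le\frac34\omega^2$.

Integrating out the arguments of $z$ and $t$, we find
\[
\int_\Omega\omega^2=C\sigma L^2\int_{\{h<L/2\}}\det D^2\Phi\;d\alpha\,d\beta\le C\sigma L^2e^L\le e^{-L}.
\]
Here we used that the gradient of $\Phi$ maps $\{h<L/2\}$ injectively into $[-e^{L/2},0]^2$. This proves (ii). Finally, the values $\alpha=\beta=1$ are attained in $U$, which gives (iii).
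\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The average over $Z$ of the function $g$ of a product metric on $Y\times Z$ is the function $g$ of the first factor. So we may assume $X=Y$.

Let $k=\lfloor L/\log L\rfloor$ and $\pi(z,w)=(z^k,w^k)$. Then $\omega'=\frac1k\pi^*\omega=\omega_Y+dd^c\varphi'$, where
\[
\varphi'=\phi_k(z)+\phi_k(w)+\tfrac1k\varphi\circ\pi,\qquad\phi_k(z)=\tfrac1k\log(1+|z|^{2k})-\log(1+|z|^2).
\]
The functions $\phi_k$ are uniformly Lipschitz on $\PP^1$, and $\pi$ is $k$-Lipschitz. By Proposition \ref{p1}(i),
\[
\varpi_{\varphi'}(r)\le Cr+C\min\Big\{\frac{(\log L)^2}L,\ r\exp(e^{6L})\Big\}.
\]
If $r\le\exp(-2e^{6L})$, the minimum is at most $\sqrt r$. Otherwise $\log\log\frac1r\le7L$. In both cases $\varpi_{\varphi'}(r)\le C_\gamma(\log\log\frac1r)^{-\gamma}$ for all $\gamma<1$, uniformly in $N$. The same bound holds for the potentials $(1-\delta)\varphi'$ of the K\"ahler metrics
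\[
\omega_\delta=(1-\delta)\omega'+\delta\omega_Y,\qquad0<\delta<\tfrac12 .
\]
Let $\mu_\delta,\Delta_\delta,g_\delta$ be associated with $\omega_\delta$, and let $\Gamma=-\inf g_\delta$. It remains to show that $\Gamma\ge c\log L$ when $\delta$ is small.

Let $\chi$ be smooth, concave and nondecreasing, with $\chi(x)=x$ for $x\le L/2-2$ and $\chi$ constant on $[L/2-1,\infty)$. Extend $\chi(h)$ to $Y$ by this constant, and put $f=\frac1k\chi(h)\circ\pi$. Then $f\ge0$ is smooth, $f\ge(L/2-2)/k$ off $\pi^{-1}(\Omega)$, and $dd^cf\wedge\omega'\le\omega'^2$ on $Y$. Let $\nu$ be the restriction of $\omega'^2$ to $\{f<5/k\}$, normalized to have mass one. With a constant $C_N$ independent of $\delta$,
\[
(\Delta_\delta f)\,\mu_\delta\le2\mu_\delta+C_N\delta\,\mu_X,\qquad\nu\le C_N\,\mu_\delta .
\]
The function $\mathcal G(y)=\int(g_\delta(x,y)+\Gamma)\,d\nu(x)$ thus satisfies $0\le\mathcal G\le C_N\Gamma$ and $\int\mathcal G\,d\mu_\delta=\Gamma$. By \eqref{green},
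\[
\int f\,d\mu_\delta-\int f\,d\nu=\int\mathcal G\,\Delta_\delta f\,d\mu_\delta\le(2+C_N^2\delta)\,\Gamma .
\]
Since $\int_{\pi^{-1}(\Omega)}\omega'^2=\int_\Omega\omega^2\le e^{-L}$, we have $\mu_\delta(\pi^{-1}(\Omega))\le\frac12$ for small $\delta$. The left-hand side is then at least $(L/4-6)/k\ge\frac15\log L$. So $\Gamma\ge\frac1{15}\log L$ for small $\delta$, and we let $N\to\infty$.
\end{proof}

\section{Application to the subsolution problem}

We first extract a local statement from Proposition \ref{p1}. Let $W=\{|\zeta|<1,\ |w|<e^2\}\subset\mathbb C^2$.

\begin{lemma}\label{l5}
There are smooth psh functions $\rho_N$ on $\mathbb C^2$, converging locally uniformly to $\log^+|w|^2$, and points $x_N\in W\cap\{|w|\le1\}$, with the following property for large $N$. If $\psi\in C(\overline W)$ is psh, $\psi\le0$ and $(dd^c\psi)^2\ge(dd^c\rho_N)^2$ in $W$, then $\psi(x_N)\le-\frac13$.
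\end{lemma}

\begin{proof}
Take $\varphi,\omega,\Omega,h$ from Proposition \ref{p1}. Replacing $w$ by $1/w$ if necessary, we may assume that $h<5$ at a point of $\Omega$ with $0<|w|\le1$. This time let $k=\lfloor L\rfloor$ and $\pi(\zeta,w)=(\zeta,w^k)$, and let $x_N$ be a preimage of that point. Put
\[
\rho_N=\frac1k\Big(\log(1+|\zeta|^2)+\log(1+|w|^{2k})+\varphi\circ\pi\Big).
\]
Then $dd^c\rho_N=\frac1k\pi^*\omega\ge0$ and $\rho_N\to\log^+|w|^2$ locally uniformly. Let $\varepsilon=\sup_W\big|\rho_N-\log^+|w|^2\big|$. On $W'=W\cap\pi^{-1}(\Omega)$ consider
\[
f=\tfrac1k\,h\circ\pi+\tfrac18\rho_N-\tfrac12+\varepsilon .
\]
By Proposition \ref{p1}(ii),
\begin{equation}\label{super}
dd^cf\wedge dd^c\rho_N\le\tfrac78(dd^c\rho_N)^2\qquad\text{on }W'.
\end{equation}
At a point of $\partial W'$, either $h\circ\pi=L/2$ or $|w|=e^2$. In both cases $f\ge0$. Also $f(x_N)\le5/k+2\varepsilon-\frac12\le-\frac13$ for large $N$.

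Suppose that $\psi(x_N)>f(x_N)$. For small $\delta>0$, the function $\psi+\delta\log(|w|/e^2)-f$ then has a positive maximum at a point of $W'$ with $w\ne0$. At this point $dd^c\rho_N>0$ and $dd^c\log|w|=0$. A pluripotential subsolution with continuous right-hand side is a viscosity subsolution \cite[Proposition 1.3]{EGZ}. Hence $dd^cf\ge0$ and $(dd^cf)^2\ge(dd^c\rho_N)^2$ at this point. By the arithmetic-geometric inequality, this contradicts \eqref{super}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $B$ be the ball of radius $10$ about the origin, with coordinates $(z,w)$, and let $\phi_0=\log^+|w|^2$. For $j\ge J$ put
\[
z_j=2^{-j},\qquad\delta_j=20e^{-4^j},\qquad\ell_j=4^{-j}\log\frac{|z-z_j|}{20},
\]
\[
\Sigma_j=\{|z-z_j|<\delta_j\},\qquad D_j=\{|z-z_j|<2^{-j-2}\}.
\]
The sets $D_j$ are disjoint, $\ell_j\le0$ on $\overline B$, and $\ell_j<-1$ on $\Sigma_j$. Choose $J\ge4$ so large that $\ell_j\ge-\frac14$ off $D_j$ for all $j\ge J$, and $\sum_j\ell_j(0)\ge-\frac1{32}$.

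Let $R_j(z,w)=\rho_{N_j}((z-z_j)/\delta_j,w)$, with $N_j$ so large that Lemma \ref{l5} applies and $|R_j-\phi_0|\le2^{-j}$ on $\overline B$. Define psh functions
\[
b_j=8\cdot2^{-j}\max(\ell_j,-1),\qquad\phi_j=\max(\phi_0+b_j,\ R_j-5\cdot2^{-j}).
\]
Then $\phi_j=R_j-5\cdot2^{-j}$ on $\Sigma_j$, and $\phi_j=\phi_0+b_j$ near the complement of $D_j$. Also $-8\cdot2^{-j}\le\phi_j-\phi_0\le0$. So the series
\[
\tilde\phi=\phi_0+\sum_{j\ge J}(\phi_j-\phi_0)
\]
converges uniformly on $\overline B$, and $-1\le\tilde\phi\le5$. Its partial sums are psh, since locally they have the form $\phi_i+\sum_{j\ne i}b_j$ or $\phi_0+\sum_jb_j$. Thus $\tilde\phi$ is continuous and psh, and $\tilde\phi-R_j$ is psh on $\Sigma_j\cap B$. Put
\[
\nu=\sum_{j\ge J}\mathbf 1_{\Sigma_j\cap\{|w|<e^2\}}\,(dd^cR_j)^2,\qquad\phi=\max\big(\tilde\phi-6,\ |z|^2+|w|^2-100\big).
\]
Then $\phi$ vanishes on $\partial B$, and it equals $\tilde\phi-6$ on the ball of radius $9$, which contains the support of $\nu$. Hence $\nu\le(dd^c\phi)^2$.

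Suppose that $\psi\in C(\overline B)$ solves the Dirichlet problem for $\nu$. Then $\psi\le0$, and Lemma \ref{l5} provides points $p_j\in\Sigma_j\cap\{|w|\le1\}$ with $\psi(p_j)\le-\frac13$. A subsequence converges to a point $p=(0,w_\infty)\in B$, and so $\psi(p)\le-\frac13$.

On the other hand, the function
\[
v=\max\Big(\tilde\phi-6,\ 8\sum_j\ell_j\Big)
\]
is bounded, psh and nonpositive on $B$, and it equals $\tilde\phi-6$ on each $\Sigma_j\cap B$. Therefore $(dd^cv)^2\ge\nu$, and the Bedford--Taylor comparison principle gives $\psi\ge v$. In particular $\psi(p)\ge8\sum_j\ell_j(0)\ge-\frac14$, a contradiction.
\end{proof}

\end{document}
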